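\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{sublem}[equation]{Lemma}
\newtheorem{subprop}[equation]{Proposition}
\newtheorem{subcor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{para}[thm]{}
\theoremstyle{remark}
\newtheorem{subrem}[equation]{Remark}
\newtheorem{subrems}[equation]{Remarks}
\numberwithin{equation}{thm}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\M}{\mathfrak M}
\newcommand{\q}{\mathfrak q}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\tR}{\widetilde R}
\newcommand{\kb}{\bar k}
\DeclareMathOperator{\spec}{Spec}
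\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Finite images of regular schemes]{On finite images of regular schemes\\ in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quotient singularity, wild cover, absolute integral closure, local fundamental group.}
\subjclass[2020]{Primary: 14B05, 13B22. Secondary: 13A50, 14E20, 14G17}

\begin{abstract}
Let $R$ be an excellent, normal, strictly henselian local ring of residue characteristic $p>0$, having a finite extension which is regular. If the degree of that extension is prime to $p$, then $R$ is shown to be the ring of invariants of a finite group acting on a regular ring. This settles in mixed characteristic the conjecture that finite images of regular schemes have quotient singularities. The main result needs no condition on the degree, nor any separability or splitting: $R$ always degenerates to a scheme universally homeomorphic to a linear quotient singularity. One consequence is a form of Lazarsfeld's theorem on smooth images of projective space which holds for inseparable maps.
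\end{abstract}

\maketitle

\section*{Introduction}

\begin{para}\label{problem} (Finite images of smooth varieties.)
A quotient singularity is, locally, the image of a smooth variety under a finite map. The converse, for normal complex varieties, was proved for surfaces by Brieskorn \cite[Satz 2.8]{Br}, and in higher dimensions remained a conjecture until recently, see \cite[Conjecture 1.1]{Xu}. Xu has now shown that if $f\colon Y\to X$ is a finite surjective map of normal varieties over an algebraically closed field, with $Y$ smooth and $\deg f$ invertible in the field, then $X$ has quotient singularities; and likewise for complex analytic germs \cite{Xu}. A closely related theorem for varieties over a field, factoring $f$ \'etale locally into a flat map and a quotient map, appears in \cite{LS}.

Two problems lie beyond Xu's theorem.

(i) Does it hold for schemes of \emph{mixed characteristic,} with ``regular'' in place of ``smooth''? There is then no Frobenius endomorphism, and $Y$ need not be smooth over any base.

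(ii) What remains true, in mixed or in equal characteristic, when the residue characteristic \emph{divides} $\deg f$? Then $\CO_X$ need not be a direct summand of $f_*\CO_Y$, and $X$ need not be Cohen--Macaulay.

We answer (i) affirmatively, as a special case of an answer to (ii).
\end{para}

\begin{para}\label{results} (Degeneration to a linear quotient.)
Let $R$ be an excellent, normal, strictly henselian local ring, of dimension $d$ and residue characteristic $p>0$, and let $\kb$ be an algebraic closure of its residue field. A \emph{regular cover} of $R$ is a regular local ring $S\supset R$ which is a finite $R$-module. Suppose there is one. Then the fundamental group $\pi$ of the regular locus of $\spec R$ is finite; let $\tR\subset S$ be the normal ring corresponding to the universal covering, so that $R=\tR^{\pi}$.

We associate to $S$ a representation $\rho\colon\pi\to\GL_d(\kb)$ and a $\pi$-invariant valuation of $\tR$. The main result, Theorem~\ref{main}, says that
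\emph{the graded ring $\gr R$ of this valuation admits a universal homeomorphism}
\[
\mathbb A^d_{\kb}\big/\rho(\pi)\longrightarrow\spec(\gr R),
\]
\emph{that the kernel of $\rho$ is a $p$-group, and that $\tR$ is regular whenever its degree under $S$ is prime to $p$.}

Thus every finite normal image of an excellent regular scheme degenerates, at a point of positive residue characteristic, to a linear quotient singularity up to inseparability. If the degree of the covering is prime to that characteristic then the image is itself a quotient singularity (Corollary~\ref{tame}).

There is a global application. By a theorem of Lazarsfeld \cite{La}, a smooth variety $X$ which is the image of $\PP^n$ under a finite \emph{separable} map is isomorphic to $\PP^n$ (see also \cite[V.3]{Ko}). For inseparable maps this fails, as odd-dimensional quadrics in characteristic 2 show. We prove in Theorem~\ref{proj} that for an arbitrary finite map in characteristic $p$, \emph{$X$ is a finite cover of $\PP^n$ of $p$-power degree, and degenerates to a purely inseparable image of $\PP^n$.}

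\begin{subrems}
(a) When $p$ divides the degree, neither the inseparability nor the passage to a degeneration can be removed from the description of $\tR$, see \S\ref{examples}. We do not assert in that case that $R$ itself is a ring of invariants of a regular ring.

(b) Residue characteristic zero is not treated here. For varieties and analytic spaces it is covered by \cite{Xu}.
\end{subrems}
\end{para}

\begin{small}
\begin{para} (The method and its antecedents.)
The strategy of studying an auxiliary ideal of $S$ with invariance properties, by way of the flatness of some extension of $S$, comes from \cite{Xu}, where the extension is given by Frobenius. We use instead the absolute integral closure $R^+$, whose Cohen--Macaulayness is due to Hochster and Huneke \cite{HH} in characteristic $p$ and to Bhatt \cite{Bh} in mixed characteristic.

Our ideal $\q$ is the largest one whose two pullbacks to certain Cohen--Macaulay $S\otimes_RS$-algebras agree. No trace or splitting enters into its definition. Maximality forces $\q/\q^2$ to be free over $S/\q$, so that $\q$ is a parameter ideal by the theorem of Ferrand and Vasconcelos; and $\rho$ is the Galois action on its generators. Among the algebras used are those obtained by gluing two copies of $\spec R^+$ along a divisor. They serve to eliminate the reflections.
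\end{para}
\end{small}

\section{Preliminaries}

Here we fix notation and state the results to be quoted from elsewhere.

\begin{para}\label{setup}
Throughout \S\S1--3, $(R,\m)$ is an excellent, normal, strictly henselian local domain of dimension $d\ge1$ and residue characteristic $p>0$, and $(S,\n,k)$ is a regular cover of $R$. Then $S$ too is strictly henselian, of dimension $d$. For a ring $T$ between $R$ and $S$, the degree of the extension of fraction fields is written $[S:T]$.

Let $A\supset S$ be the integral closure of $R$ in an algebraic closure of its fraction field. Since $R$ is henselian, $A$ is local. Its maximal ideal is denoted $\M$, and $\kb:=A/\M$. Set
\[
\CG:=\Aut_R(A),
\]
the absolute Galois group of the fraction field of $R$. As $R/\m$ is separably closed, $\kb$ is purely inseparable over $R/\m$. Hence \emph{$\CG$ acts trivially on $\kb$.}
\end{para}

\begin{para}\label{inertia}
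For a prime $P$ of $A$ lying over a height-one prime of $R$, the \emph{inertia group} is
\[
I_P:=\{\sigma\in\CG\mid \sigma a-a\in P\text{ for all }a\in A\}.
\]
Let $\CG_0$ be the closed (normal) subgroup generated by all these $I_P$. The normalization of $R$ in a finite Galois extension is \'etale over $R$ in codimension one if and only if $\CG_0$ acts trivially on it. Let $\tR\subset A$ be the union of all such normalizations.

\emph{One has $\tR\subset S$.} Indeed, if $T$ is one of these normalizations then the normalization of the compositum $TS$ is \'etale over $S$ in codimension one. It is therefore \'etale over $S$, by purity of the branch locus \cite[X, 3.4]{SGA2}, and so equal to $S$.

Thus $\tR$ is a normal local domain, finite over $R$, with $\Aut_{\tR}(A)=\CG_0$. The group
\[
\pi:=\CG/\CG_0=\Aut_R(\tR)
\]
is finite, of order $[\tR:R]$, and $R=\tR^\pi$. Again by purity, $\tR$ is \'etale over the regular locus of $\spec R$, and $\pi$ is the fundamental group of that locus.
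\end{para}

\begin{para}\label{CM}
We use the following theorem, proved in \cite{HH} when $p=0$ in $B$, and in \cite[Theorem 5.1]{Bh} in general.

\emph{Let $(B,\m_B)$ be an excellent normal local domain of residue characteristic $p>0$, with absolute integral closure $B^+$. Then $H^i_{\m_B}(B^+)=0$ for $i<\dim B$.}

This applies to $B=R$. For $P$ as in \S\ref{inertia}, it applies also to the normalization of $R/(P\cap R)$, which is finite over $R$, local, of dimension $d-1$, and has $A/P$ as absolute integral closure. So
\begin{equation}\label{vanish}
H^i_\m(A)=0\quad(i<d),\qquad H^i_\m(A/P)=0\quad(i<d-1).
\end{equation}
\end{para}

An ideal of $S$ will be called \emph{open} if it contains a power of $\n$. (The unit ideal is open.)

\begin{lem}\label{exact}
Let $s\colon S\to C$ be a local homomorphism of local rings, with $H^i_\m(C)=0$ for $i<d$. For open ideals $\fc\subset\fb$ of $S$, the natural map is an isomorphism
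\[
(\fb/\fc)\otimes_SC\xrightarrow{\ \sim\ }s(\fb)C/s(\fc)C;
\]
and $s^{-1}\big(s(\fb)C\big)=\fb$.
\end{lem}

\begin{proof}
Since $\m S$ is $\n$-primary, $H^i_\n(C)=0$ for $i<d$. Hence $\Ext^i_S(k,C)=0$ for $i<d$. Self-duality of the Koszul resolution of $k$ gives
\[
\Tor_1^S(k,C)\cong\Ext_S^{d-1}(k,C)=0.
\]
By induction on length, $\Tor_1^S(S/\fb,C)=0$, whence the first assertion. Applying it to $\fb\subset\fb':=s^{-1}(s(\fb)C)$, one gets $(\fb'/\fb)\otimes_SC=0$. Since $k\otimes_SC\ne0$, the finite module $\fb'/\fb$ has no quotient isomorphic to $k$, and so it vanishes.
\end{proof}

\begin{para}\label{Fitting}
Fitting ideals of finitely presented modules depend only on the isomorphism class of the module, and commute with arbitrary base change. If $M\neq0$ is an $S$-module of finite length, minimally generated by $\mu$ elements, then $\Fitt_{\mu-1}(M)$ is generated by the entries of a minimal presentation matrix of $M$. It is contained in $\n$. It contains the annihilator of $M$, and so is open.

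We need also the theorem of Ferrand and Vasconcelos (\cite{Va}, or \cite[Theorem 2.2.8]{BH}): \emph{if $I$ is a nonzero proper ideal of finite projective dimension in a noetherian local ring $B$, and $I/I^2$ is a free $B/I$-module, then $I$ is generated by a regular sequence.}
\end{para}

\section{Balanced ideals}

\begin{para}\label{tests}
By a \emph{test pair} we mean a pair of $R$-algebra maps $s,t\colon S\to C$ of one of the following two types.

\smallskip
(I) For $\sigma\in\CG$:
\[
C:=A,\qquad s(b):=b,\qquad t(b):=\sigma b.
\]

(II) For $P$ as in \S\ref{inertia} and $\sigma\in I_P$:
\begin{gather*}
C:=\{(a',a'')\in A\times A\mid a'-a''\in P\},\\
s(b):=(b,b),\qquad t(b):=(b,\sigma b).
\end{gather*}

\begin{sublem}\label{testflat}
In any test pair, both $s$ and $t$ satisfy the hypotheses of Lemma~\textup{\ref{exact}}.
\end{sublem}

\begin{proof}
For type (I), see \eqref{vanish}. In type (II), the two coordinates of an element of $C$ have the same residue in $\kb$, and the element is a unit if that residue is nonzero. So $C$ is local, as are $s$ and $t$. The vanishing of $H^i_\m(C)$ for $i<d$ results from \eqref{vanish} and the exact sequence of $R$-modules
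\[
0\longrightarrow C\longrightarrow A\oplus A\longrightarrow A/P\longrightarrow0.\qedhere
\]
\end{proof}
\end{para}

\begin{defn}\label{defq}
An open ideal $\fb\subset S$ is \emph{balanced} if $s(\fb)C=t(\fb)C$ for every test pair. We write $\q$ for the sum of all balanced ideals other than $S$.
\end{defn}

Sums and products of balanced ideals are balanced, and so is $\m S$. Thus $\q$ is the largest proper balanced ideal, and $\m S\subset\q\subset\n$. An automorphism of $S$ taking $R$ onto itself extends to $A$ and permutes the test pairs; therefore it preserves $\q$.

The maximality of $\q$ will be used only through the next Lemma.

\begin{lem}\label{free}
If $\fb$ and $\fc$ are balanced ideals with $\q\fb\subset\fc\subset\fb$, then $\fb/\fc$ is a free $S/\q$-module.
\end{lem}

\begin{proof}
Set $M:=\fb/\fc$, and let $\mu$ be its minimal number of generators. We may assume $\mu>0$. For any test pair, Lemmas~\ref{exact} and~\ref{testflat} give isomorphisms of $C$-modules
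\[
M\otimes_{S,s}C\cong s(\fb)C/s(\fc)C=t(\fb)C/t(\fc)C\cong M\otimes_{S,t}C.
\]
By \S\ref{Fitting}, then, $\Fitt_{\mu-1}(M)$ is a proper balanced ideal, and so is contained in $\q$. In other words, a minimal presentation matrix of $M$ vanishes modulo $\q$. Hence $M=M/\q M\cong(S/\q)^\mu$.
\end{proof}

\begin{prop}\label{param}
The ideal $\q$ is generated by a regular sequence $x_1,\dots,x_d$.
\end{prop}

\begin{proof}
By Lemma~\ref{free}, $\q/\q^2$ is free over $S/\q$. As $S$ is regular, the theorem of Ferrand and Vasconcelos applies. The sequence has length $d$ because $\q$ is $\n$-primary.
\end{proof}

\begin{para}\label{rep}
Fix such a sequence. Then $\bigoplus_j\q^j/\q^{j+1}$ is the polynomial ring over $S/\q$ in the classes $X_1,\dots,X_d$ of the $x_i$. Write $X$ for $(X_1,\dots,X_d)$. By Lemma~\ref{exact},
\[
\q^jA/\M\q^jA=(\q^j/\q^{j+1})\otimes_S\kb.
\]
So there are identifications of graded rings
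\begin{equation}\label{cone}
k[X]=\bigoplus_{j\ge0}\q^j/\n\q^j\ \subset\ \bigoplus_{j\ge0}\q^jA/\M\q^jA=\kb[X].
\end{equation}
For $a\in\q^jA$, let $\ini_j(a)$ be its class in $\kb[X]$, a form of degree $j$ (possibly zero).

Any $\sigma\in\CG$ preserves $\M$ and acts trivially on $\kb$. It also preserves $\q A$, since $\q$ is balanced. Hence $\CG$ acts on $\kb[X]$ by graded $\kb$-algebra automorphisms. This action is a homomorphism $\rho\colon\CG\to\GL_d(\kb)$, with
\begin{equation}\label{equiv}
\ini_j(\sigma a)=\rho(\sigma)\ini_j(a)\qquad(a\in\q^jA).
\end{equation}

\begin{subprop}\label{unram}
The homomorphism $\rho$ is trivial on $\CG_0$, and so defines a representation $\rho\colon\pi\to\GL_d(\kb)$.
\end{subprop}

\begin{proof}
The kernel of $\rho$ contains the open subgroup $\Aut_S(A)$, and so is closed. It suffices then to show that $\rho(\sigma)=1$ for $\sigma\in I_P$.

Use the test pair of type (II) given by $P$ and $\sigma$. Since $t(\q)\subset s(\q)C$, there are elements $(c'_{ij},c''_{ij})\in C$ such that
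\[
x_i=\sum_jc'_{ij}x_j,\qquad \sigma x_i=\sum_jc''_{ij}x_j.
\]
Apply $\ini_1$ to the first equation. The $X_j$ being linearly independent, the matrix $(c'_{ij})$ is the identity modulo $\M$. The same holds for $(c''_{ij})$, because $c'_{ij}-c''_{ij}\in P\subset\M$. Now the second equation gives $\rho(\sigma)X_i=X_i$.
\end{proof}
\end{para}

\section{The degeneration}

\begin{para}\label{filtration}
For $T=R$ or $T=\tR$, set
\[
F^jT:=T\cap\q^j=T\cap\q^jA,\qquad \gr T:=\bigoplus_{j\ge0}F^jT/F^{j+1}T.
\]
(The two descriptions of $F^jT$ agree by Lemma~\ref{exact}. The second shows that $F^j\tR$ is $\pi$-stable.) For $0\neq r\in\tR$, let $v(r)$ be the largest $j$ with $r\in F^j\tR$.

The ring $\gr T$ is a degeneration of $T$ in the usual sense. Namely, with $F^jT:=T$ for $j<0$, the Rees algebra $\bigoplus_{j\in\mathbb Z}(F^jT)z^{-j}$ becomes $T[z,z^{-1}]$ when the nonzerodivisor $z$ is inverted, and becomes $\gr T$ modulo $z$.

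The maps $\ini_j$ define a homomorphism of graded rings
\begin{equation}\label{in}
\ini\colon\gr T\longrightarrow k[X].
\end{equation}

\begin{sublem}\label{inj}
The map \eqref{in} is injective.
\end{sublem}

\begin{proof}
It is enough to treat $T=\tR$. Let $0\ne r\in\tR$ and $j:=v(r)$. We must show that $\ini_j(r)\ne0$.

Let $\Omega\subset F^j\tR$ be the $\pi$-orbit of $r$. For every test pair, the sets $s(\Omega)$ and $t(\Omega)$ are equal: in type (I), $\sigma$ permutes $\Omega$, and in type (II), $\sigma\in\CG_0$ fixes each element of $\tR$. Hence the ideal
\[
\fc:=\q^{j+1}+\Omega S\subset\q^j
\]
is balanced. By Lemma~\ref{free}, $\q^j/\fc$ is free over $S/\q$, so that $N:=\fc/\q^{j+1}$ is a direct summand of $\q^j/\q^{j+1}$. Since $r\notin\q^{j+1}$, this summand is nonzero. Therefore $N\otimes_Sk$ is a nonzero subspace of $\q^j/\n\q^j$. But by \eqref{equiv} this subspace is spanned by the forms $\rho(\sigma)\ini_j(r)$, $\sigma\in\pi$. So $\ini_j(r)\ne0$.
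\end{proof}

From now on $\gr T$ is regarded as a subring of $k[X]$.

\begin{sublem}\label{power}
Let $q$ be the largest power of $p$ dividing $[S:T]$. If a form $h\in k[X]$ is fixed by $\rho(\Aut_T(A))$, then $h^q\in\gr T$.
\end{sublem}

\begin{proof}
Write $n:=[S:T]=qn'$, and $h=\ini_j(b)$ with $b\in\q^j$. The characteristic polynomial of multiplication by $b$, on the fraction field of $S$ over that of $T$, has the form
\[
\prod_{i=1}^n(Y-\sigma_ib)\qquad\big(\sigma_i\in\Aut_T(A)\big),
\]
with repetitions allowed. Its coefficients lie in the normal ring $T$. Each $\sigma_ib$ lies in $\q^jA$, and $\ini_j(\sigma_ib)=h$. Hence the $q$-th elementary symmetric function $e$ of the $\sigma_ib$ lies in $T\cap\q^{jq}A=F^{jq}T$, and
\[
\ini_{jq}(e)=\binom nq h^q=n'h^q,
\]
the last equality holding because $(1+Y)^n=(1+Y^q)^{n'}$ in characteristic $p$. Since $n'$ is a unit in $T$, we have $h^q=\ini_{jq}(e/n')$.
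\end{proof}
\end{para}

Here now is the main result.

\begin{thm}\label{main}
Let $R$ be an excellent, normal, strictly henselian local ring of dimension $d\ge1$ and residue characteristic $p>0$, and let $S$ be a regular cover of $R$. Let $\tR$, $\pi$, $\rho$ and $v$ be as above, and let $q$ be the largest power of $p$ dividing $[S:\tR]$.

\textup{(i)} The function $v$ is a $\pi$-invariant valuation of $\tR$, positive on the maximal ideal. Its graded ring $\gr\tR$ is a subring of $k[X]$ containing the $q$-th power of every element of $k[X]$, and $\pi$ acts on it via $\rho$.

\textup{(ii)} The ring $\gr R$ is a finitely generated $R/\m$-subalgebra of $\kb[X]^{\rho(\pi)}$, and the resulting map
\[
\mathbb A^d_{\kb}\big/\rho(\pi)\longrightarrow\spec(\gr R)
\]
is a universal homeomorphism.

\textup{(iii)} The kernel of $\rho\colon\pi\to\GL_d(\kb)$ is a $p$-group.

\textup{(iv)} If $p\nmid[S:\tR]$ then $\tR$ is regular, $S$ is a free $\tR$-module, and $\q$ is generated by the maximal ideal of $\tR$.
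\end{thm}

\begin{proof}
(i) By Lemma~\ref{inj}, $\gr\tR$ is a domain, so that $v$ is a valuation. In degree 0 that Lemma says that $F^1\tR=\tR\cap\n$, the maximal ideal $\widetilde\m$ of $\tR$. The assertions about $\pi$ follow from \S\ref{filtration} and \eqref{equiv}. By Proposition~\ref{unram}, Lemma~\ref{power} with $T=\tR$ applies to every form in $k[X]$; and the $q$-th power map is additive.

(ii) The inclusion $\gr R\subset\kb[X]^{\rho(\pi)}$ follows from \eqref{equiv}. Let $h\in\kb[X]$ be an invariant form. Since $\kb$ is purely inseparable over $k$, some $h^{p^e}$ lies in $k[X]$; and by Lemma~\ref{power} with $T=R$, a further $p$-power of $h$ lies in $\gr R$. By additivity, every element of $\kb[X]^{\rho(\pi)}$ has a $p$-power in $\gr R$. So the map in question is a universal homeomorphism. It follows too that the finitely generated $R/\m$-algebra $k[X]$ is integral over $\gr R$, whence $\gr R$ is finitely generated, by the Artin--Tate lemma.

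(iii) Suppose that $\tau\in\ker\rho$ has prime order $\ell\ne p$. Choose $r_0\in\tR$ with $r:=\tau r_0-r_0\ne0$, and set $j:=v(r)$. Then $\sum_{i=0}^{\ell-1}\tau^ir=0$. Applying $\ini_j$ gives $\ell\ini_j(r)=0$, contrary to Lemma~\ref{inj}.

(iv) Here $q=1$, so by (i) there are $y_1,\dots,y_d\in F^1\tR$ with $\ini_1(y_i)=X_i$. By \eqref{cone} and Nakayama's lemma, $\q=(y_1,\dots,y_d)S$. The trace, divided by $[S:\tR]$, is an $\tR$-linear retraction $\theta\colon S\to\tR$. Since $\widetilde\m\subset\q$,
\[
\widetilde\m=\theta(\widetilde\m)\subset\theta(\q)=(y_1,\dots,y_d)\tR\subset\widetilde\m.
\]
Thus $\tR$ is regular and $\q=\widetilde\m S$. The Cohen--Macaulay $\tR$-module $S$ is then free, by the Auslander--Buchsbaum formula.
\end{proof}

Problem (i) of \S\ref{problem} is answered by:

\begin{subcor}\label{tame}
Let $f\colon Y\to Z$ be a finite surjective map of excellent integral schemes, with $Y$ regular and $Z$ normal. Let $z\in Z$ have residue characteristic $p>0$ not dividing $\deg f$. Then $z$ has an \'etale neighborhood of the form $V/\pi$, where $V$ is a regular affine scheme and $\pi$ is a finite group of order prime to $p$.
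\end{subcor}

\begin{proof}
We may assume $z$ is not the generic point. The strict henselization $R$ of $\CO_{Z,z}$ is normal, and excellent \cite{Gr}. The scheme $Y\times_Z\spec R$ is a disjoint union of spectra of regular covers of $R$, whose degrees add up to $\deg f$. So one of these covers, say $S$, has degree prime to $p$. Since $[S:R]=[S:\tR]\,|\pi|$, Theorem~\ref{main}(iv) shows that $R=\tR^\pi$ with $\tR$ regular and $p\nmid|\pi|$.

The finite $R$-algebra $\tR$, with its $\pi$-action, descends to a finite scheme $V$ over an affine \'etale neighborhood $U$ of $z$, with $U=V/\pi$ and with $V$ regular above the given point of $U$. The regular locus of $V$ being open, one concludes by shrinking $U$.
\end{proof}

\begin{subcor}
An excellent, normal, strictly henselian local ring of residue characteristic $p>0$ is regular if and only if its regular locus is simply connected and it has a regular cover of degree prime to $p$.
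\end{subcor}

\begin{proof}
Necessity is clear. Sufficiency is the case $\tR=R$ of Theorem~\ref{main}(iv).
\end{proof}

\begin{subrem}
Theorem~\ref{main} applies also to bases of equidimensional maps. Let $Y\to Z$ be a dominant finite-type map of excellent integral schemes, with $Y$ regular, $Z$ normal, and generic fiber of dimension $r$. Let $y$ be a closed point of the fiber over $z$, at which that fiber has dimension $r$. Then $\dim\CO_{Y,y}=\dim\CO_{Z,z}+r$. By prime avoidance there are $r$ elements, part of a regular system of parameters of $\CO_{Y,y}$, which restrict to a system of parameters on the fiber. The strict henselization of the quotient by these elements is a regular cover of the strict henselization of $\CO_{Z,z}$.
\end{subrem}

\begin{para}\label{examples}
The following examples indicate the limits of Theorem~\ref{main}. In all of them $k$ is algebraically closed, of characteristic $p$.

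\smallskip
{\bf(a)} \emph{Every normal graded ring allowed by \textup{(i)} occurs.} Let $D\subset k[X]$ be a normal graded $k$-subalgebra containing all $p^e$-th powers, and let $R\subset S:=k[[X]]$ be its completion. Then $\CG$ fixes $S$ elementwise, so that $s=t$ in every test pair. Hence $\q=\n$, $\tR=R$, and $\gr R=D$.

\smallskip
{\bf(b)} \emph{The hypothesis in \textup{(iv)} is needed in mixed characteristic.} With $W$ the ring of Witt vectors of $k$, take
\[
R:=W[[u_1^p,\,u_1u_2,\,u_2^p]]\subset S:=W[[u_1,u_2]].
\]
This extension has prime degree $p$, and is not \'etale at the prime $pS$. So $\tR$ is the singular ring $R$.

\smallskip
{\bf(c)} \emph{In equal characteristic, $\spec\tR$ itself need not be universally homeomorphic to a regular scheme.} Let $\Gamma:=\mathbb F_p^3$ act on $S:=k[[u_1,u_2,w_1,w_2,w_3]]$, with $(a,b,c)$ fixing the $w_i$ and sending
\[
u_1\mapsto u_1+aw_1+cw_3,\qquad u_2\mapsto u_2+bw_2+cw_3.
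\]
Set $R:=S^\Gamma$. The inertia groups of the three primes $w_iS$ generate $\Gamma$, so $\tR=R$. The inertia group of the height-two prime $\mathfrak P:=(w_1-w_3,\,w_2-w_3)$ has order $p$. It is generated by $(-1,-1,1)$, whose fixed scheme is defined by $\mathfrak P$. Consequently the punctured spectrum of the strict henselization of $R$ at $\mathfrak P\cap R$ has a connected \'etale cover of degree $p$. By purity and the topological invariance of the \'etale site, this cannot happen on a scheme universally homeomorphic to a regular one.
\end{para}

\section{Images of projective space}

\begin{para}\label{projsetup}
Let $k$ be algebraically closed, of characteristic $p>0$, and let
\[
f\colon\PP^n_k\to Z\qquad(n\ge1)
\]
be a finite surjective map onto a smooth projective variety. The image of $f^*\colon\Pic Z\to\Pic\PP^n=\mathbb Z$ is $m\mathbb Z$ for some $m>0$. Fix an invertible sheaf $L$ with $f^*L\cong\CO(m)$. It is ample, and generates $\Pic Z$ modulo numerical equivalence. There results a finite extension of normal graded rings
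\[
R_0:=\bigoplus_{i\ge0}H^0(Z,L^i)\ \subset\ S_0:=k[u_0,\dots,u_n],
\]
under which $H^0(Z,L^i)$ goes into the forms of degree $mi$. Let $R\subset S$ be the completions at the vertices. This is a regular cover, with $d=n+1$.

The group $k^\times$ acts on $S$ by scaling the $u_i$, and preserves $R$. A closed $k^\times$-stable subspace of $S$ contains the homogeneous components of its elements, since its image in each $S/\n^j$ is graded.

\begin{sublem}\label{sc}
With this choice of $L$, one has $\tR=R$.
\end{sublem}

\begin{proof}
The subring $\tR\subset S$ is closed and $k^\times$-stable. So it is the completion of the normal graded ring $T:=\tR\cap S_0$, which is finite over $R_0$. The divisible group $k^\times$ normalizes the finite group $\pi$, and hence centralizes it. Thus $\pi$ acts on $T$ by graded automorphisms, with $T^\pi=R_0$.

Let $U$ and $\widetilde U$ be the complements of the vertices in $\spec R_0$ and $\spec T$. Then $U$ is a $\mathbb G_m$-torsor over $Z$, and so is smooth. The locus where $\spec T\to\spec R_0$ is not \'etale is a closed cone. By \S\ref{inertia} it is contained in the vertex, as one sees after completion. So $\widetilde U\to U$ is an \'etale Galois covering with group $\pi$.

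We claim that \emph{each $\tau\in\pi$ acts on $T$ as scaling by an $m$-th root of unity.} The normal variety $Y:=\proj T$ is a finite image of $\PP^n$, so for a prime $\ell\ne p$, $H^*(Y,\mathbb Q_\ell)$ injects into $H^*(\PP^n,\mathbb Q_\ell)$. It therefore has a basis consisting of powers of the class pulled back from $L$, and these are fixed by $\tau$. The Lefschetz number of $\tau$ on $Y$ is then $n+1\ne0$. By the Lefschetz--Verdier formula \cite[III]{SGA5}, $\tau$ has a fixed point on $Y$. In other words, $\tau y=\zeta y$ for some closed point $y\in\widetilde U$ and some $\zeta\in k^\times$. Projecting to $U$, one finds that $\zeta^m=1$. So scaling by $\zeta$ is an $R_0$-automorphism of $T$, i.e., an element of $\pi$. It agrees with $\tau$ at $y$; and as $\pi$ acts freely on $\widetilde U$, it equals $\tau$.

For $i\in\mathbb Z$, let $T^{(i)}$ be the sum of the components of $T$ of degree congruent to $i$ modulo $m$. By the claim, $T^{(0)}=R_0$. Suppose that $T^{(i)}\ne0$. Over $U$ the trace form of $T$ is perfect, and the trace vanishes on $T^{(j)}$ when $m\nmid j$. So the ideal $T^{(i)}T^{(-i)}\subset R_0$ has no zeros on $U$. Over $U$ the module $T^{(i)}$ is locally free, being a direct summand of $T$; and its rank is one, because multiplication by a nonzero element of $T^{(-i)}$ embeds it in $R_0$. Hence the graded module $T^{(i)}$ defines an invertible sheaf $M$ on $Z$, and its inclusion in $S_0$ defines a surjection $f^*M\to\CO(i)$. Thus $f^*M\cong\CO(i)$, and $m$ divides $i$. This proves that $T=R_0$.
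\end{proof}
\end{para}

\begin{thm}\label{proj}
Let $Z$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$, admitting a finite surjective map $\PP^n\to Z$, $n\ge1$. Let $L$ be an ample generator of $\Pic Z$ modulo numerical equivalence.

\textup{(i)} The degree $(L^n)$ is a power of $p$.

\textup{(ii)} There is a finite map $Z\to\PP^n$ whose degree is a power of $p$.

\textup{(iii)} There is a flat projective family over $\mathbb A^1$, isomorphic to $Z\times\mathbb G_m$ over $\mathbb G_m$, whose fiber $Z_0$ over $0$ is integral and admits a finite universal homeomorphism $\PP^n\to Z_0$.
\end{thm}

\begin{proof}
Keep the notation of \S\ref{projsetup}. By the remark following Definition~\ref{defq}, $\q$ is $k^\times$-stable. So its generators, now numbered $x_0,\dots,x_n$, can be taken to be homogeneous. The ideals $F^jR_0:=R_0\cap\q^j$ are homogeneous, and
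\[
D:=\gr R=\bigoplus_{j\ge0}F^jR_0/F^{j+1}R_0.
\]
Thus $D$ inherits from $R_0$ a second grading, with the same Hilbert series
\[
H(t)=\sum_{i\ge0}\dim H^0(Z,L^i)\,t^i.
\]
For the rest of the proof, degrees in $D$ refer to this grading.

By Lemma~\ref{sc} and Theorem~\ref{main}(i), there is a power $q$ of $p$ such that
\[
k[X_0^q,\dots,X_n^q]\subset D\subset k[X_0,\dots,X_n].
\]
These inclusions are $k^\times$-equivariant. So $X_i^q$ is a homogeneous element of $D$, of degree $w_i:=q\deg(x_i)/m$. In particular $w_i$ is a positive \emph{integer.} The rank $r$ of $D$ over $k[X_0^q,\dots,X_n^q]$ divides $q^{n+1}$, and
\[
(L^n)=\lim_{t\to1}\,(1-t)^{n+1}H(t)=\frac r{w_0\cdots w_n}.
\]
Hence $(L^n)$ and all the $w_i$ are powers of $p$. This gives (i).

Lift $X_i^q\in D$ to $y_i\in H^0(Z,L^{w_i})\cap F^qR_0$. The filtration $F$ is finite on each $H^0(Z,L^i)$, and $D$ is finite over $k[X_0^q,\dots,X_n^q]$. Therefore $R_0$ is finite over $k[y_0,\dots,y_n]$, so that the $y_i$ have no common zero on $Z$. With $w:=\max w_i$, the sections $y_i^{w/w_i}$ of $L^w$ define a finite map $Z\to\PP^n$ of degree $w^n(L^n)$. This gives (ii).

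For (iii), let $\mathcal R:=\bigoplus_{j\in\mathbb Z}(F^jR_0)z^{-j}$ be the Rees algebra, graded as $R_0$ is, with $z$ of degree 0. Each graded piece is a finite free $k[z]$-module. One has $\mathcal R[z^{-1}]=R_0[z,z^{-1}]$ and $\mathcal R/z\mathcal R=D$; and lifts of finitely many bihomogeneous generators of $D$ generate $\mathcal R$ over $k[z]$. So $\proj\mathcal R\to\spec k[z]$ is a flat projective family, equal to $Z\times\mathbb G_m$ away from 0, with integral special fiber $Z_0=\proj D$.

Finally, adjoin elements $U_i$ with $U_i^{w_i}=X_i$. They all have the same degree $1/q$. Since the $w_i$ are powers of $p$, the finite extension $D\subset k[U_0,\dots,U_n]$ is purely inseparable. It induces the desired map $\PP^n\to Z_0$.
\end{proof}

\end{document}
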